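\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand{\textproc}[1]{\text{\emph{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\TED}{\operatorname{TED}}
\newcommand{\eps}{\varepsilon}
\newcommand{\softO}{\widetilde O}
\newcommand{\cM}{\mathcal M}
\newcommand{\rnd}[1]{\lfloor #1\rfloor_t}
\newcommand{\up}{\operatorname{up}}
\newcommand{\down}{\operatorname{down}}

\title{A Near-Quadratic $(1+\varepsilon)$-Approximation for\\
Weighted Tree Edit Distance over Arbitrary Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the edit distance between two ordered labeled trees with \(n\) nodes in total, where an arbitrary metric specifies the cost of each edit. Computing it exactly is at least as hard as finding a negative triangle in a weighted graph. Boroujeni, Ghodsi, Hajiaghayi, and Seddighin~\cite{BGHS} gave a near-quadratic approximation scheme for unit costs. We obtain such a scheme for every metric. For \(0<\eps\le1\), a deterministic algorithm finds a \((1+\eps)\)-approximate edit sequence in \(\softO(n^2/\eps^2)\) time, regardless of the range of the costs. Every deterministic constant-factor approximation needs \(\Omega(n^2)\) metric queries, so the dependence on \(n\) is optimal for deterministic algorithms up to logarithmic factors. Our starting point is the mass potential that Mader, Tavasoli, and Wang~\cite{MTW} used for strings.
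\end{abstract}

\section{Introduction}

The \emph{tree edit distance} measures how much work is needed to turn one ordered labeled tree into another by deleting, inserting, and relabeling nodes. Deleting a node puts its children in its place, in their original order, and insertion is the inverse operation. The measure goes back to Tai~\cite{Tai} and is a standard way to compare RNA secondary structures, XML documents, and syntax trees. Labels in these applications often carry numerical or semantic information, and the price of an edit depends on them.

Formally, let \(F\) and \(G\) be ordered forests with labels in \(\Sigma\), and put \(n=|F|+|G|\). We have oracle access to a metric \(\rho\) on \(\Sigma\cup\{\bot\}\). Relabeling a node from \(x\) to \(y\) costs \(\rho(x,y)\), and deleting or inserting a node labeled \(x\) costs \(\rho(x,\bot)\). The \emph{weighted tree edit distance} \(\TED(F,G)\) is the cost of the cheapest edit sequence from \(F\) to \(G\). The costs are real numbers of unrestricted magnitude.

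\paragraph{Exact computation.}
Zhang and Shasha~\cite{ZS} computed tree edit distance in \(O(n^4)\) time. Klein~\cite{Klein} reduced this to \(O(n^3\log n)\), and Demaine, Mozes, Rossman, and Weimann~\cite{DMRW} to \(O(n^3)\). Bringmann, Gawrychowski, Mozes, and Weimann~\cite{BGMW} reduced negative-triangle detection on \(n\) vertices to weighted tree edit distance on \(O(n)\) nodes. Nogler, Polak, Saha, Vassilevska Williams, Xu, and Ye~\cite{NPSVXY} then proved that the weighted problem is equivalent to All-Pairs Shortest Paths. They also gave an \(O(n^{2.6857})\)-time algorithm for unit costs, for which Mao~\cite{Mao} had first broken the cubic barrier. Restricting to metric costs does not make the exact problem easier (Section~\ref{sec:mappings}).

\paragraph{Unit-cost approximation.}
Akutsu, Fukagawa, and Takasu~\cite{AFT} obtained an \(O(n^{3/4})\)-approximation for trees of bounded degree by comparing Euler strings. Boroujeni, Ghodsi, Hajiaghayi, and Seddighin~\cite{BGHS} gave a \((1+\eps)\)-approximation in near-quadratic time for every constant \(\eps>0\); this is the earlier result closest to ours. Seddighin and Seddighin~\cite{SS} achieved factor \(3+\eps\) in strongly subquadratic time. Hu, Kociumaka, Nogler, and Saha~\cite{HKNS} recently studied approximation in near-linear time, along with sublinear and dynamic algorithms.

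\paragraph{Bounded weighted tree edit distance.}
If every edit costs at least one and the distance is \(k\), it can be computed in \(O(n+\operatorname{poly}(k))\) time, as shown by Das, Gilbert, Hajiaghayi, Kociumaka, and Saha~\cite{DGHKS} and improved by Kociumaka and Shahali~\cite{KS}. Under a general metric, \(k\) can be far larger than \(n\) even when a single edit suffices.

\paragraph{Arbitrary metrics.}
For strings, Kuszmaul~\cite{Kuszmaul} gave a polynomial-factor approximation in strongly subquadratic time. Mader, Tavasoli, and Wang~\cite{MTW} reached factor \(3+\eps\) in \(\softO(n^{7/4}/\eps^8)\) randomized time, and Das, Kipouridis, and Kociumaka~\cite{DKK} reached the same factor with exponent \(1.6\). Strings can always be compared exactly in quadratic time. For trees, it has to our knowledge remained open whether near-quadratic time suffices even for a \((1+\eps)\)-approximation under metric costs.

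\paragraph{Our contribution.}
We answer this question affirmatively and determine the deterministic complexity of the problem, for each fixed \(\eps\), up to logarithmic factors.

\begin{theorem}\label{thm:main}
Given nonempty forests \(F,G\), a metric \(\rho\), and \(0<\eps\le1\), a deterministic algorithm finds an edit sequence from \(F\) to \(G\) of cost at most \((1+\eps)\TED(F,G)\) in \(\softO(|F|\,|G|/\eps^2)\) time.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let \(\alpha\ge1\) and \(N\ge4\alpha\). Every deterministic \(\alpha\)-approximation algorithm for \(\TED\) makes at least \(N^2/(16\alpha^2)\) metric queries on some pair of \(N\)-node paths.
\end{theorem}

The algorithm uses the triangle inequality only for triangles through \(\bot\). In particular, it handles uniform insertion and deletion costs with an arbitrary nonnegative relabeling matrix. If the ratio between insertion and deletion costs is polynomially bounded, it also approximates the distances between all \(|F|\,|G|\) pairs of rooted subtrees in the same time (Theorem~\ref{thm:bounded}). Theorem~\ref{thm:lower} does not apply to randomized algorithms, and we do not determine their complexity.

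\section{Overview}\label{sec:overview}

We write both forests as parenthesis strings \(X\) and \(Y\). Klein's algorithm considers \(O(n\log n)\) intervals of \(X\) and compares each with all \(\Theta(n^2)\) windows of \(Y\). Our goal is to answer the same comparisons approximately while storing far fewer values. Rounding a window by a few positions does not work, because one of those positions may hold a very expensive node.

\paragraph{Locating a window by mass.}
We take our solution to this difficulty from Mader, Tavasoli, and Wang~\cite{MTW}. Give each parenthesis a mass equal to the deletion cost of its node. Two fragments that can be aligned at cost \(t\) have masses within \(t\) of each other, and this remains true after the masses are clipped. Once one end of a window is known, the other end therefore lies in a mass interval of length \(O(t)\). A grid with mass spacing \(\eta t\) has \(O(1/\eta)\) points in that interval, and rounding to it costs \(O(\eta t)\). As in~\cite{MTW}, we record the resulting comparisons as boxes at geometrically increasing thresholds \(t\). We clip only once, at both ends of the cost range, so that logarithmically many thresholds suffice.

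\paragraph{Two sides of a spine.}
Trees add a difficulty that strings do not have. Following Klein, we split a forest into a \emph{spine} of nested nodes and smaller trees hanging on its two sides. Matching a spine node ties a position on the left to a position on the right. There may be \(\Theta(n)\) such ties, so we cannot afford a rounding error proportional to the total distance at each of them.

We instead look at two consecutive matched spine nodes. Between them the left and right sides are independent. We call this part of the alignment a \emph{hop}, and we round it at a threshold proportional to its own cost. The errors of all hops then add up to a small fraction of the optimum.

\paragraph{Meeting at a checkpoint.}
A hop joins one pair of nodes to another, so there are \(\Theta(n^4)\) possible hops. To avoid listing them, we give each spine index \(O(\log n)\) checkpoints so that any two indices share a checkpoint between them. This is the standard two-edge shortcutting of a path~\cite{AS}. The inner pair writes its value to each of its checkpoints, and the outer pair reads from each of its own. At a given threshold, the mass potential leaves either pair only \(O(1/\eta)\) possible cuts on the left and \(O(1/\eta)\) on the right. Each pair of nodes thus does \(\softO(1/\eta^2)\) work. The two ends of a hop find each other because both lists contain the rounded cuts of the optimal alignment.

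\paragraph{Organization.}
Section~\ref{sec:prelim} defines window costs and proves the mass inequalities. Section~\ref{sec:algorithm} states the algorithm. Section~\ref{sec:rough} gives the rough estimate and the clipping step, Section~\ref{sec:grid} the grids and table operations, and Section~\ref{sec:spine} the treatment of a spine. Sections~\ref{sec:proof} and~\ref{sec:lower} prove Theorems~\ref{thm:main} and~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

A metric query, an arithmetic operation on costs, and a comparison each take constant time. The notation \(\softO\) hides powers of \(\log(n/\eps)\). We put \(\Lambda=\lfloor\log_2n\rfloor+1\).

\subsection{Mappings and Euler strings}\label{sec:mappings}

The \emph{Euler string} of a forest is obtained by a left-to-right depth-first traversal that writes an opening parenthesis on entering a node and a closing parenthesis on leaving it. Let \(X\) and \(Y\) be the Euler strings of \(F\) and \(G\), indexed from zero. For \(v\in G\), let \(o(v)\) and \(c(v)\) be the positions of its parentheses in \(Y\).

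A \emph{mapping} is a set \(\cM\) of node pairs \((u,v)\in F\times G\) with the following property. Pairing the opening parentheses of \(u\) and \(v\), and likewise their closing parentheses, gives a one-to-one order-preserving matching between \(X\) and \(Y\). Write \(\rho(u,v)\) for the distance between the labels of \(u\) and \(v\), and \(g(u)\) for the distance from the label of \(u\) to \(\bot\). We call \(g(u)\) the \emph{gap cost} of \(u\). A mapping pays \(\rho\) for each pair and \(g\) for each unmatched node. With \(w(u,v)=g(u)+g(v)-\rho(u,v)\), its cost is
\[
 \sum_{u\in F}g(u)+\sum_{v\in G}g(v)-\sum_{(u,v)\in\cM}w(u,v).
\]
Each mapping gives an edit sequence of the same cost. For metric costs, the minimum cost of a mapping equals \(\TED(F,G)\)~\cite{Tai}.

From now on we define \(\TED\) through mappings and assume only that gap costs are nonnegative and that
\begin{equation}\label{eq:gap}
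 |g(u)-g(v)|\le\rho(u,v)\qquad(u\in F,\ v\in G).
\end{equation}
Every metric satisfies~\eqref{eq:gap}. It implies \(w(u,v)\le2\min\{g(u),g(v)\}\).

For exact computation, metric costs are as general as arbitrary costs. Given any weights \(w\), choose a positive upper bound \(W\) on them and give all nodes distinct labels. Set \(\rho(u,v)=2W-\max\{w(u,v),0\}\) for \(u\in F\) and \(v\in G\), and set all other nonzero distances to \(W\). The nonzero distances lie in \([W,2W]\), so they form a metric, and the maximum total weight of a mapping is unchanged.

\subsection{Window costs and mass}

The \emph{mass} of a parenthesis is the gap cost of its node. For an interval \(I\) of \(X\), let \(M(I)\) be its total mass. A \emph{cut} is an integer \(z\in\{0,\ldots,|Y|\}\), and \(M_Y(z)\) is the mass of the first \(z\) parentheses of \(Y\). We write \(M(Y)=M_Y(|Y|)\). A node \emph{lies in} an interval if both of its parentheses do.

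A \emph{window} is any pair \((a,b)\) of cuts. If \(a\le b\), it represents positions \(a,\ldots,b-1\), and we define
\[
 d(I;a,b)=M(I)+M_Y(b)-M_Y(a)-2\max_{\cM}\sum_{(u,v)\in\cM}w(u,v),
\]
where \(\cM\) ranges over mappings between nodes lying in \(I\) and nodes lying in the window. Equivalently, each unmatched parenthesis pays its mass and each matched pair of parentheses pays \(\rho\). Thus \(d(X;0,|Y|)=2\TED(F,G)\).

Rounding can make two cuts cross. Much as connection costs are used in~\cite{OpenAI}, we allow this at a price. For \(a\ge b\), put
\[
 d(I;a,b)=M(I)+3\bigl(M_Y(a)-M_Y(b)\bigr).
\]
The two definitions agree when \(a=b\). We always have \(d(I;a,b)\le M(I)+3M(Y)\).

The first lemma is the analogue for trees of the mass potential of~\cite{MTW}.

\begin{lemma}\label{lem:mass}
For every interval \(I\) and window \((a,b)\),
\[
 \bigl|M(I)-\bigl(M_Y(b)-M_Y(a)\bigr)\bigr|\le d(I;a,b).
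\]
\end{lemma}
\begin{proof}
For \(a\ge b\) this follows from the definition. For \(a<b\), fix an optimal mapping. An unmatched parenthesis contributes its mass to the cost and, up to sign, the same amount to the mass difference. A matched pair contributes \(\rho(u,v)\) to the cost and \(g(u)-g(v)\) to the difference. Apply~\eqref{eq:gap} and sum.
\end{proof}

\begin{lemma}\label{lem:move}
For every interval \(I\) and windows \((a,b)\) and \((a',b')\),
\[
 |d(I;a,b)-d(I;a',b')|\le3|M_Y(a)-M_Y(a')|+3|M_Y(b)-M_Y(b')|.
\]
\end{lemma}
\begin{proof}
It suffices to move one cut across one parenthesis, say of the node \(v\). Then either both windows have their first cut at least their second, or both have it at most their second. In the former case \(d\) changes by exactly \(3g(v)\).

In the latter case the larger window has \(g(v)\) more mass and admits every mapping of the smaller one. Conversely, a mapping for the larger window becomes one for the smaller after removing the pair containing \(v\), if there is one. That pair has weight at most \(2g(v)\). Hence the cost of the larger window minus that of the smaller lies in \([-3g(v),g(v)]\).
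\end{proof}

A split \(I=I_1I_2\) into consecutive intervals is \emph{clean} if no node has one parenthesis in each part.

\begin{lemma}\label{lem:split}
Let \(I=I_1I_2\). For all cuts \(a,m,b\),
\[
 d(I;a,b)\le d(I_1;a,m)+d(I_2;m,b).
\]
If the split is clean, then for all \(a,b\) some \(m\) attains equality.
\end{lemma}
\begin{proof}
If \(a\le m\le b\), take the union of the two optimal mappings. If \(a\le b<m\), that case and Lemma~\ref{lem:move} give
\[
 d(I;a,b)\le d(I_1;a,b)+M(I_2)
 \le d(I_1;a,m)+3\bigl(M_Y(m)-M_Y(b)\bigr)+M(I_2),
\]
which is the claimed bound. The case \(m<a\le b\) is symmetric. Finally, every interval \(J\) and window \((x,y)\) satisfy \(d(J;x,y)\ge M(J)+3(M_Y(x)-M_Y(y))\), by definition when \(x\ge y\) and by Lemma~\ref{lem:mass} otherwise. Adding this bound for \(I_1\) and \(I_2\) settles the case \(a>b\).

Now let the split be clean. If \(a\ge b\), take \(m=a\). Otherwise fix an optimal mapping. Since it preserves order, some \(m\in[a,b]\) separates the partners of parentheses in \(I_1\) from the partners of those in \(I_2\). Each matched node of \(F\) lies in one of the two parts, so the mapping splits at \(m\).
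\end{proof}

Let \(I\) be the Euler string of the subtree rooted at \(u\), and let \(I^\circ\) be \(I\) without its first and last parentheses. Adding the pair \((u,v)\) to an optimal mapping between their descendants shows that
\begin{equation}\label{eq:root}
 d\bigl(I;o(v),c(v)+1\bigr)\le2\rho(u,v)+d\bigl(I^\circ;o(v)+1,c(v)\bigr).
\end{equation}

\section{Main algorithm}\label{sec:algorithm}

\subsection{Boxes and tables}

A \emph{box} for an interval \(I\) is a triple \((a,b,\lambda)\) with \(\lambda\ge d(I;a,b)\). A \emph{table} \(T\) for \(I\) stores boxes and answers a query for any window with a value \(T(a,b)\ge d(I;a,b)\). Section~\ref{sec:grid} describes how it does so. For \(\gamma\ge1\), the table is \emph{\(\gamma\)-accurate} if
\[
 T(a,b)\le\gamma\,d(I;a,b)\qquad\text{for every window }(a,b).
\]
If \(I\) is empty or a single parenthesis, only the empty mapping is available, and prefix masses give \(d(I;a,b)\) in constant time. We regard this formula as a \emph{trivial} \(1\)-accurate table.

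\subsection{Peeling and the main loop}

Let \(Q\) be a nonempty balanced interval of \(X\), that is, the Euler string of a sequence of sibling subtrees. Following Klein~\cite{Klein}, we \emph{peel} it into nested balanced intervals
\[
 Q=Q_0\supset Q_1\supset\cdots\supset Q_p=\varnothing.
\]
If \(Q_{i-1}\) is a single tree, step \(i\) is a \emph{root step}. It removes the two parentheses of the root \(u_i\), which we call a \emph{spine node}. Otherwise step \(i\) is a \emph{side step}. It removes whichever of the first and last trees has fewer nodes, breaking ties arbitrarily. This \emph{side tree} has at most half of the nodes of \(Q\). Each step removes a node, so \(p\le n\).

The procedure \emph{Solve}\((Q)\) of Section~\ref{sec:spine} builds a table for \(Q\) after calling itself on every side tree. Algorithm~\ref{alg:main} applies it to \(X\) once the gap costs have been clipped to a polynomial range.

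\begin{algorithm}[H]
\caption{Weighted tree edit distance approximation}\label{alg:main}
\small
\begin{algorithmic}[1]
\Require nonempty forests \(F,G\), costs satisfying~\eqref{eq:gap}, and \(0<\eps\le1\)
\State Compute the rough estimate \(E\) of Lemma~\ref{lem:rough}
\If{\(E=0\)}
  \State \Return the mapping of cost zero from Lemma~\ref{lem:rough}
\EndIf
\State \(\tau\gets\eps E/(8n)\) and \(\Delta\gets7n^2E\)
\State Clip every gap cost to \([\tau,\Delta]\), then divide all costs by \(\tau\)
\State Build the grids of Section~\ref{sec:grid} with \(\eta=\eps/(288\Lambda^2)\)
\State \(T\gets\Call{Solve}{X}\)
\State \Return the mapping recovered from the query \(T(0,|Y|)\)
\end{algorithmic}
\end{algorithm}

\section{A rough distance estimate}\label{sec:rough}

Throughout this section, \(D=\TED(F,G)\) refers to the original costs.

\subsection{Aligning the Euler strings}

Consider order-preserving matchings between \(X\) and \(Y\) that pair opening with opening and closing with closing parentheses. We do not require the two parentheses of a node to be treated consistently. Charge \(g\) for each unmatched parenthesis and \(\rho\) for each pair, and let \(E\) be the minimum cost. The usual dynamic program for strings computes \(E\) and an optimal matching in \(O(|F|\,|G|)\) time.

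\begin{lemma}\label{lem:rough}
We have \(E/2\le D\le3n^2E\). If \(E=0\), the matched nodes of positive gap cost form a mapping of cost zero.
\end{lemma}
\begin{proof}
A mapping induces a matching of twice its cost, so \(E\le2D\).

For the other direction, fix a matching of cost \(E\). At least one of the \(n+1\) disjoint intervals \((jE,(j+1)E]\), \(1\le j\le n+1\), contains no gap cost. Let \(\theta=jE\) be its lower end. Call a node and its parentheses \emph{heavy} if its gap cost exceeds \(\theta\), and hence exceeds \(\theta+E\).

A heavy parenthesis must be matched, because its mass exceeds \(E\). By~\eqref{eq:gap}, the mass of its partner is smaller by at most \(E\), so the partner is heavy too. The matching therefore restricts to a bijection between the heavy parentheses of \(X\) and those of \(Y\), preserving order and orientation.

The heavy parentheses of either forest form a balanced string. In such a string, the sequence of orientations determines which parentheses belong to the same node. The bijection thus comes from a mapping between the heavy nodes. Its pairs cost at most \(E/2\) in total, and every other node costs at most \(\theta\). Consequently,
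\[
 D\le E/2+n(n+1)E\le3n^2E.
\]
If \(E=0\), then \(\theta=0\), and this is the mapping in the statement.
\end{proof}

\subsection{Clipping the gap costs}

Suppose \(E>0\), and let \(\tau,\Delta\) be as in Algorithm~\ref{alg:main}. The \emph{clipped instance} keeps the relabeling costs and has gap costs
\[
 \tilde g(u)=\min\{\max\{g(u),\tau\},\Delta\}.
\]

\begin{lemma}\label{lem:clip}
The clipped instance satisfies~\eqref{eq:gap}, and the ratio between any two of its gap costs is at most \(56n^3/\eps\). A \((1+\eps/2)\)-approximate mapping for it has original cost at most \((1+\eps)D\).
\end{lemma}
\begin{proof}
Clipping does not increase the difference between two numbers, so it preserves~\eqref{eq:gap}. The ratio is at most \(\Delta/\tau=56n^3/\eps\).

No gap cost grows by more than \(\tau\). The clipped optimum is therefore at most \(D+n\tau\le(1+\eps/4)D\), and the given mapping has clipped cost at most
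\[
 (1+\eps/2)(1+\eps/4)D\le(1+\eps)D\le6n^2E<\Delta.
\]
In particular, it leaves no node with \(g(u)>\Delta\) unmatched. Each unmatched node thus has \(g(u)\le\tilde g(u)\), and the original cost is at most the clipped cost.
\end{proof}

\section{Candidate windows}\label{sec:grid}

In this section and the next, all gap costs lie in \([1,\Phi]\) for some \(\Phi\ge1\). We fix \(0<\eta\le1\) and put
\[
 \kappa=1+24\eta.
\]

\subsection{Threshold grids}

The \emph{thresholds} are \(t_\ell=2^\ell/\eta\) for \(\ell=0,1,\ldots\), up to the first one that is at least \(6(M(X)+M(Y))\). There are \(O(\log(n\Phi))\) of them. The last one exceeds the sum of any two window costs for disjoint intervals of \(X\).

For a threshold \(t\), we build a grid \(\Gamma_t\) by scanning the cuts from left to right. We mark cut \(0\). Afterwards we mark a cut whenever its prefix mass exceeds that of the last marked cut by at least \(\eta t\). Let \(\rnd z\) be the last marked cut at or before \(z\), and put
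\[
 e_t(z)=M_Y(z)-M_Y(\rnd z)<\eta t.
\]
We precompute these values for all cuts and thresholds. For a real number \(y\), the \emph{candidates} near mass \(y\) are
\[
 N_t(y)=\{z\in\Gamma_t:|M_Y(z)-y|\le2t\}.
\]
They are consecutive in \(\Gamma_t\), so binary search locates them. For \(0\le x\le6(M(X)+M(Y))\), let \(t(x)\) be the smallest threshold that is at least \(x\).

\begin{lemma}\label{lem:grid}
The grids have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Every set \(N_t(y)\) has at most \(4/\eta+1\) elements.
\item If \(|M_Y(z)-y|\le t\), then \(\rnd z\in N_t(y)\).
\item If \(t=t(x)\), then \(e_t(z)\le2\eta x\) for every cut \(z\).
\end{enumerate}
\end{lemma}
\begin{proof}
The prefix masses of distinct marked cuts differ by at least \(\eta t\), which gives (i). Property (ii) follows from \(e_t(z)<\eta t\le t\). For (iii), suppose first that \(t=t_0\). Then \(\eta t=1\), and every parenthesis has mass at least one. All cuts are marked, so \(e_t(z)=0\). If \(t>t_0\), then \(t<2x\), and \(e_t(z)<\eta t<2\eta x\).
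\end{proof}

A nontrivial table for \(I\) is a balanced search tree with keys \((t,a,b)\), where \(a,b\in\Gamma_t\). An entry \(T[t,a,b]\) is an upper bound on \(d(I;a,b)\), and absent entries count as \(+\infty\). A query returns
\begin{equation}\label{eq:query}
 T(a,b)=\min_t\Bigl\{T\bigl[t,\rnd a,\rnd b\bigr]+3e_t(a)+3e_t(b)\Bigr\}.
\end{equation}
By Lemma~\ref{lem:move}, this is at least \(d(I;a,b)\). It takes \(\log^{O(1)}(n\Phi)\) time to compute.

\subsection{Extending a box}

Every table entry is created by one operation. Suppose \(I=I_1I'I_2\), where any of the parts may be empty. Let \(T,A,B\) be tables for \(I,I_1,I_2\), respectively, and let \((a',b',\lambda)\) be a box for \(I'\). The operation \emph{Extend}\((T,A,B,a',b',\lambda)\) goes through all thresholds \(t\) and all
\[
 x\in N_t\bigl(M_Y(a')-M(I_1)\bigr),\qquad
 y\in N_t\bigl(M_Y(b')+M(I_2)\bigr),
\]
and performs the update
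\[
 T[t,x,y]\gets\min\bigl\{T[t,x,y],\ A(x,a')+\lambda+B(b',y)\bigr\}.
\]
Two applications of Lemma~\ref{lem:split} show that the new value is at least \(d(I;x,y)\). By Lemma~\ref{lem:grid}(i), the operation takes \(\eta^{-2}\log^{O(1)}(n\Phi)\) time.

\begin{lemma}\label{lem:extend}
Suppose \(A\) and \(B\) are \(\gamma\)-accurate. Fix any window \((a,b)\), and put \(r=d(I_1;a,a')+d(I_2;b',b)\). At all times after the operation, the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For every threshold \(t\ge r\),
\[
 T\bigl[t,\rnd a,\rnd b\bigr]\le\lambda+\gamma\bigl(r+3e_t(a)+3e_t(b)\bigr).
\]
\item \(T(a,b)\le\lambda+\kappa\gamma r\).
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mass}, \(M_Y(a)\) is within \(r\) of \(M_Y(a')-M(I_1)\), and \(M_Y(b)\) is within \(r\) of \(M_Y(b')+M(I_2)\). If \(t\ge r\), Lemma~\ref{lem:grid}(ii) shows that the operation considers \(x=\rnd a\) and \(y=\rnd b\). Accuracy and Lemma~\ref{lem:move} give
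\[
 A(x,a')\le\gamma\bigl(d(I_1;a,a')+3e_t(a)\bigr),\qquad
 B(b',y)\le\gamma\bigl(d(I_2;b',b)+3e_t(b)\bigr).
\]
Entries never increase, so (i) follows. For (ii), take \(t=t(r)\) in~\eqref{eq:query}. Part (i) and Lemma~\ref{lem:grid}(iii) yield
\[
 T(a,b)\le\lambda+\gamma\bigl(r+6e_t(a)+6e_t(b)\bigr)\le\lambda+\gamma(1+24\eta)r.\qedhere
\]
\end{proof}

The error factor in (ii) multiplies \(r\) but not \(\lambda\). This will let us pass through any number of matched spine nodes without compounding it.

\subsection{Concatenation}

Given tables \(A,B\) for consecutive intervals \(I_1,I_2\), the operation \emph{Concat}\((A,B)\) starts with an empty table \(T\) for \(I_1I_2\). It calls \emph{Extend}\((T,A,B,z,z,0)\) for every cut \(z\), with \(I'\) empty.

\begin{lemma}\label{lem:concat}
If \(A,B\) are \(\gamma\)-accurate and the split \(I_1I_2\) is clean, then \emph{Concat}\((A,B)\) is \(\kappa\gamma\)-accurate.
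\end{lemma}
\begin{proof}
For any window \((a,b)\), Lemma~\ref{lem:split} provides a cut \(z\) with \(d(I_1;a,z)+d(I_2;z,b)=d(I_1I_2;a,b)\). Apply Lemma~\ref{lem:extend}(ii) to the call for this \(z\).
\end{proof}

\section{Sources and checkpoints}\label{sec:spine}

Fix a nonempty balanced interval \(Q\) with peeling \(Q_0\supset\cdots\supset Q_p\). For \(0\le i\le j\le p\), define the intervals \(L_{i,j}\) and \(R_{i,j}\) by
\[
 Q_i=L_{i,j}\,Q_j\,R_{i,j}.
\]
Each spine node removed in steps \(i+1,\ldots,j\) has one parenthesis in \(L_{i,j}\) and the other in \(R_{i,j}\). Every node lying in one of these two intervals belongs to a side tree, and each side tree is removed in a single step. Hence, for \(i\le h\le j\), the splits
\begin{equation}\label{eq:clean}
 L_{i,j}=L_{i,h}L_{h,j},\qquad R_{i,j}=R_{h,j}R_{i,h}
\end{equation}
are clean.

\subsection{The outermost matched spine node}

A \emph{source} consists of an index \(j\), a window \((a',b')\), and an \emph{ideal value} \(\lambda^*\). There are two kinds.
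\begin{itemize}[leftmargin=*]
\item At index \(p\), every cut \(z\) gives a source with window \((z,z)\) and \(\lambda^*=0\).
\item If step \(j+1\) is a root step, every \(v\in G\) gives a source at index \(j\) with window \((o(v),c(v)+1)\) and
\[
 \lambda^*=2\rho(u_{j+1},v)+d\bigl(Q_{j+1};o(v)+1,c(v)\bigr).
\]
\end{itemize}
In both cases \(\lambda^*\ge d(Q_j;a',b')\); for the second kind this is~\eqref{eq:root}.

\begin{lemma}\label{lem:source}
For every index \(i\) and window \((a,b)\), some source with index \(j\ge i\) satisfies
\[
 d(L_{i,j};a,a')+\lambda^*+d(R_{i,j};b',b)\le d(Q_i;a,b).
\]
\end{lemma}
\begin{proof}
If \(a\ge b\), the source at index \(p\) with \(z=a\) gives equality. Otherwise fix an optimal mapping for \(d(Q_i;a,b)\).

Suppose it matches a spine node. Let \(u_{j+1}\) be the outermost such node, so that \(j\ge i\), and let \(v\) be its partner. The spine nodes of steps \(i+1,\ldots,j\) are unmatched. Every other matched node of \(F\) therefore lies in \(L_{i,j}\), in \(Q_{j+1}\), or in \(R_{i,j}\). Since the mapping preserves order, its partner lies in the window \((a,o(v))\), \((o(v)+1,c(v))\), or \((c(v)+1,b)\), respectively. The cost of the mapping is thus at least the three window costs plus \(2\rho(u_{j+1},v)\). The source at index \(j\) for \(v\) proves the claim.

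If no spine node is matched, each matched node of \(F\) lies in \(L_{i,p}\) or in \(R_{i,p}\). Some cut \(z\in[a,b]\) separates the partners of these two groups, and we use the source at index \(p\) for \(z\).
\end{proof}

\subsection{Checkpoints and range tables}

The \emph{checkpoints} of the indices \(i\) and \(j\) are
\[
 \up(i)=\bigl\{2^k\lceil i/2^k\rceil:0\le k\le\Lambda\bigr\}\cap[0,p],\qquad
 \down(j)=\bigl\{2^k\lfloor j/2^k\rfloor:0\le k\le\Lambda\bigr\}.
\]
Since \(2^\Lambda>p\), every set \(\down(j)\) contains \(0\).

\begin{lemma}\label{lem:checkpoint}
If \(0\le i\le j\le p\), then some \(h\in[i,j]\) belongs to both \(\up(i)\) and \(\down(j)\).
\end{lemma}
\begin{proof}
If \(i=0\), take \(h=0\). Otherwise let \(k\) be largest such that \([i,j]\) contains a multiple \(h\) of \(2^k\). Then \(k<\Lambda\). This multiple is unique, because one of any two consecutive multiples is divisible by \(2^{k+1}\). Hence \(h=2^k\lceil i/2^k\rceil=2^k\lfloor j/2^k\rfloor\).
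\end{proof}

We need tables \(A_{i,j}\) for \(L_{i,j}\) and \(B_{i,j}\) for \(R_{i,j}\) whenever \(j\in\up(i)\) or \(i\in\down(j)\). We call them \emph{range tables}.

\begin{lemma}\label{lem:ranges}
Given \(\gamma_0\)-accurate tables for the side trees, all range tables can be built with \(O(p\Lambda^2)\) calls to \emph{Concat}. Each of them is \(\kappa^{3\Lambda-1}\gamma_0\)-accurate.
\end{lemma}
\begin{proof}
If \(j\le i+1\), each of \(L_{i,j}\) and \(R_{i,j}\) is empty, a single parenthesis, or a side tree. Its table is therefore trivial or given.

Next we handle the at most \(2p\) dyadic ranges \([x2^k,(x+1)2^k]\subseteq[0,p]\) in order of increasing \(k\), concatenating the tables of the two halves. By~\eqref{eq:clean} and Lemma~\ref{lem:concat}, the result is \(\kappa^k\gamma_0\)-accurate, and \(k\le\Lambda-1\).

Any range is a union of at most \(2\Lambda\) consecutive dyadic ranges. Concatenating their tables one at a time loses at most \(2\Lambda\) further factors of \(\kappa\). We do this for each of the \(O(p\Lambda)\) required ranges.
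\end{proof}

\subsection{Processing a spine}

We keep a table \(C_h\) for each \(Q_h\), initially empty. A source at index \(j\) is extended into \(C_h\) for every \(h\in\down(j)\). To estimate \(d(Q_i;a,b)\), the operation \emph{Pull}\((i,a,b)\) returns the minimum of
\begin{equation}\label{eq:pull}
 A_{i,h}(a,x)+C_h[t,x,y]+B_{i,h}(y,b)
\end{equation}
over all \(h\in\up(i)\), all thresholds \(t\), and all
\[
 x\in N_t\bigl(M_Y(a)+M(L_{i,h})\bigr),\qquad
 y\in N_t\bigl(M_Y(b)-M(R_{i,h})\bigr).
\]
By Lemma~\ref{lem:split}, the result is at least \(d(Q_i;a,b)\). The operation takes \(\eta^{-2}\log^{O(1)}(n\Phi)\) time.

\begin{algorithm}[H]
\caption{Building a table for a balanced interval}\label{alg:solve}
\small
\begin{algorithmic}[1]
\Procedure{Solve}{$Q$}
  \State Peel \(Q\) into \(Q_0\supset\cdots\supset Q_p\), and call \emph{Solve} on every side tree
  \State Build the range tables, and create empty tables \(C_0,\ldots,C_p\)
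  \For{\(j=p,p-1,\ldots,0\)}
    \For{each source at index \(j\), with window \((a',b')\)}
      \If{\(j=p\)}
        \State \(\lambda\gets0\)
      \Else
        \State Let \(v\) be the node of \(G\) that defines the source
        \State \(\lambda\gets2\rho(u_{j+1},v)+\Call{Pull}{j+1,\,o(v)+1,\,c(v)}\)
      \EndIf
      \For{each \(h\in\down(j)\)}
        \State \Call{Extend}{$C_h,A_{h,j},B_{h,j},a',b',\lambda$}
      \EndFor
    \EndFor
  \EndFor
  \State \Return \(C_0\)
\EndProcedure
\end{algorithmic}
\end{algorithm}

Each computed value \(\lambda\) is at least the ideal value of its source. Thus \((a',b',\lambda)\) is a box for \(Q_j\), as \emph{Extend} requires. It remains to bound these values from above.

\begin{lemma}\label{lem:spine}
Suppose the range tables are \(\gamma\)-accurate. Then the following hold for every index \(i\).
\begin{enumerate}[label=(\roman*),leftmargin=*]
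\item Every source at index \(i\) receives a value \(\lambda\le\kappa\gamma\lambda^*\).
\item Once all sources at indices at least \(i\) have been processed, \emph{Pull}\((i,a,b)\le\kappa\gamma\,d(Q_i;a,b)\) for every window \((a,b)\).
\end{enumerate}
Moreover, the returned table is \(\kappa\gamma\)-accurate.
\end{lemma}
\begin{proof}
We use induction on decreasing \(i\). Statement (i) is immediate for \(i=p\). For \(i<p\), it follows from (ii) at index \(i+1\) and \(\kappa\gamma\ge1\).

For (ii), take the source given by Lemma~\ref{lem:source}, with index \(j\ge i\), window \((a',b')\), and computed value \(\lambda\). Let
\[
 r=d(L_{i,j};a,a')+d(R_{i,j};b',b)
\]
be the cost of the hop, so that \(r+\lambda^*\le d(Q_i;a,b)\). Choose \(h\) as in Lemma~\ref{lem:checkpoint}. By~\eqref{eq:clean} and Lemma~\ref{lem:split}, there are cuts \(m,m'\) such that \(r=r_{\rm out}+r_{\rm in}\), where
\begin{align*}
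 r_{\rm out}&=d(L_{i,h};a,m)+d(R_{i,h};m',b),\\
 r_{\rm in}&=d(L_{h,j};m,a')+d(R_{h,j};b',m').
\end{align*}
Put \(t=t(r)\), \(x=\rnd m\), \(y=\rnd{m'}\), and \(e=e_t(m)+e_t(m')\). Lemma~\ref{lem:grid}(iii) gives \(e\le4\eta r\).

The source has been extended into \(C_h\), and \(r_{\rm in}\le t\). Lemma~\ref{lem:extend}(i) therefore gives
\[
 C_h[t,x,y]\le\lambda+\gamma(r_{\rm in}+3e).
\]
Since \(r_{\rm out}\le t\), Lemmas~\ref{lem:mass} and~\ref{lem:grid}(ii) show that \emph{Pull} considers these same values of \(h,t,x,y\). By accuracy and Lemma~\ref{lem:move},
\[
 A_{i,h}(a,x)+B_{i,h}(y,b)\le\gamma(r_{\rm out}+3e).
\]
Using (i) at index \(j\), we bound the corresponding term of~\eqref{eq:pull} by
\[
 \lambda+\gamma(r+6e)\le\kappa\gamma\lambda^*+\gamma(1+24\eta)r\le\kappa\gamma\,d(Q_i;a,b).
\]
This proves (ii).

Finally, fix a window \((a,b)\) and apply Lemma~\ref{lem:source} with \(i=0\), defining \(r\) as above. Every source is extended into \(C_0\). Hence Lemma~\ref{lem:extend}(ii) and statement (i) give
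\[
 C_0(a,b)\le\lambda+\kappa\gamma r\le\kappa\gamma\,d(Q;a,b).\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Guarantee for bounded gap costs}

\begin{theorem}\label{thm:bounded}
Suppose that~\eqref{eq:gap} holds and all gap costs lie in \([1,\Phi]\). Let \(0<\delta\le1\) and \(\eta=\delta/(144\Lambda^2)\). In deterministic time
\[
 |F|\,|G|\,\delta^{-2}\log^{O(1)}(n\Phi),
\]
one can compute a mapping of cost at most \((1+\delta)\TED(F,G)\). Within the same time, one can compute a \((1+\delta)\)-approximation of the distance between each rooted subtree of \(F\) and each rooted subtree of \(G\).
\end{theorem}
\begin{proof}
\emph{Accuracy.}
Run \emph{Solve}\((X)\). Each recursive call at least halves the number of nodes, so the recursion has at most \(\Lambda\) levels. By Lemmas~\ref{lem:ranges} and~\ref{lem:spine}, each level loses a factor of at most \(\kappa^{3\Lambda}\). Every returned table, and every answer of \emph{Pull}, is therefore accurate within a factor of
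\[
 \kappa^{3\Lambda^2}\le\exp(72\eta\Lambda^2)=\exp(\delta/2)\le1+\delta.
\]
In particular, the final table \(T\) satisfies \(T(0,|Y|)\le2(1+\delta)\TED(F,G)\).

Every node \(u\in F\) is the spine node of exactly one root step in the recursion. If this is step \(i\) of its call, then \(Q_{i-1}\) is the subtree rooted at \(u\). At the end of that call, half of \emph{Pull}\((i-1,o(v),c(v)+1)\) approximates its distance to the subtree rooted at \(v\). We evaluate this for every \(v\in G\).

\emph{Running time.}
Each node of \(F\) accounts for one root step and is the root of at most one side tree. The lengths \(p\) of all peelings thus sum to at most \(2|F|\).

A call with \(p\) steps performs \(O(p\Lambda^2)\) concatenations, each consisting of \(2|G|+1\) extensions. It also has \(O(p|G|)\) sources. Each needs at most one call to \emph{Pull} and at most \(\Lambda+1\) extensions. Altogether there are \(O(|F|\,|G|\Lambda^2)\) calls to \emph{Extend} and \emph{Pull}, including those for the subtree distances. Each takes \(\eta^{-2}\log^{O(1)}(n\Phi)\) time. This dominates the cost of building the grids.

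\emph{Recovering a mapping.}
With each entry and each source value, store the choices that attained it. Following these choices from \(T(0,|Y|)\) gives a derivation tree. We stop at intervals in which no node lies, where the empty mapping is optimal. Each remaining step applies Lemma~\ref{lem:move}, Lemma~\ref{lem:split}, or~\eqref{eq:root}. Their proofs are constructive: they discard pairs that leave a window, unite two mappings, or add one pair. Each can be carried out in \(O(|G|)\) time, and the resulting mapping has doubled cost at most \(T(0,|Y|)\).

No table is expanded twice in this derivation. Different branches concern disjoint intervals of \(X\). Along one branch, an entry depends only on tables completed before its own table was created, and on checkpoint tables of the same call with larger indices. There are \(O(|F|\Lambda^2)\) tables, and each expansion accounts for \(O(1)\) steps. Recovery therefore takes \(O(|F|\,|G|\Lambda^2)\) time.
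\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Algorithm~\ref{alg:main} computes \(E\) in \(O(|F|\,|G|)\) time. If \(E=0\), Lemma~\ref{lem:rough} supplies an optimal mapping.

Otherwise, by Lemma~\ref{lem:clip}, the clipped and rescaled instance satisfies~\eqref{eq:gap} and has gap costs in \([1,\Phi]\) for \(\Phi=56n^3/\eps\). Theorem~\ref{thm:bounded} with \(\delta=\eps/2\) finds a \((1+\eps/2)\)-approximate mapping for it in \(\softO(|F|\,|G|/\eps^2)\) time. By Lemma~\ref{lem:clip}, its original cost is at most \((1+\eps)\TED(F,G)\). Deleting the unmatched nodes of \(F\), relabeling the matched ones, and inserting the unmatched nodes of \(G\) gives the required edit sequence.
\end{proof}

\section{A lower bound for deterministic algorithms}\label{sec:lower}

The lower bound is an elementary adversary argument. An \(\alpha\)-approximation here is any value between the distance and \(\alpha\) times the distance.

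\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let \(F\) and \(G\) be paths labeled \(x_1,\ldots,x_N\) and \(y_1,\ldots,y_N\) from the root down, with all \(2N\) labels distinct. Let \(\rho\) assign distance one to every two distinct symbols, including \(\bot\). Each pair in a mapping has weight one, so the distance is \(N\). On this input the algorithm makes some number \(q\) of queries and outputs a value \(V\ge N\).

Put \(S=\lfloor N/(4\alpha)\rfloor\), so that \(S\ge N/(8\alpha)\). For some shift \(\sigma\in\{0,\ldots,S-1\}\), at most \(q/S\) of the pairs \(\{x_i,y_{i+\sigma}\}\) are queried. Obtain \(\rho'\) from \(\rho\) by reducing the distance of every unqueried pair of this form to \(1/N\). The changed pairs are disjoint, so each triangle has at most one short side and \(\rho'\) is a metric.

The algorithm receives the same answers under \(\rho'\) and again outputs \(V\). Matching \(x_i\) to \(y_{i+\sigma}\) for all \(i\le N-\sigma\) costs at most \(2\sigma+q/S+1\le2S+q/S\) under \(\rho'\). Therefore
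\[
 N\le V\le\alpha(2S+q/S)\le N/2+\alpha q/S.
\]
It follows that \(q\ge SN/(2\alpha)\ge N^2/(16\alpha^2)\).
\end{proof}

\end{document}
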